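\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\VR}{VR}
\DeclareMathOperator{\Lk}{Lk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mir}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{Shortcut Groups are not Closed under Finite Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct a torsion-free group $G$ that has a $\CAT(0)$ subgroup
  of index four but is not shortcut: every graph on which $G$ acts
  properly and cocompactly contains isometric cycles at every large
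  scale.  It follows that neither the shortcut property nor the strong
  shortcut property of groups is invariant under quasi-isometry, or
  even under finite extension, and that a quadratic Dehn function
  implies neither.

  The obstruction is a $2$-sphere in the Rips complex that survives
  every change of invariant geodesic metric.  It also shows that no
  Cayley graph of $G$ is almost convex and that, for each finite
  generating set, the Rips complexes of $G$ are noncontractible at all
  large scales, although $G$ has a finite classifying space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Nonpositive curvature conditions on groups come in two kinds.  Coarse
conditions, such as a quadratic Dehn function, can be checked in any
Cayley graph.  Fine conditions, such as being $\CAT(0)$, ask for an
action on one specially chosen space.  A basic problem is to decide
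how much fine geometry the coarse geometry of a group guarantees.

The shortcut properties of Hoda \cite{Hoda22} are a natural test for
this problem, because they are fine conditions that ask for very
little.  A graph is \emph{shortcut} if its isometric cycles have
bounded length.  It is \emph{strongly shortcut} if the same is true of
its cycles with bilipschitz constant sufficiently close to $1$.  A
group has one of these properties if some graph on which it acts
properly and cocompactly does.  Hyperbolic, systolic, Coxeter and
cocompactly cubulated groups are strongly shortcut \cite{Hoda22}.  So
are $\CAT(0)$ and asymptotically $\CAT(0)$ groups \cite{Hoda24}, as
well as Helly, coarsely injective and hierarchically hyperbolic groups
\cite{HHP}.  The class of shortcut groups is wider still, and contains
the Baumslag-Solitar group $\mathrm{BS}(1,2)$ \cite{Hoda22}.

The obstructions found in these papers are coarse.  A shortcut group
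is finitely presented with at most exponential Dehn function, and a
strongly shortcut group has simply connected asymptotic cones
\cite{Hoda22,Hoda24}.  It is also known that a particular graph can be
a bad choice.  Hoda gave a Cayley graph of $\mathrm{BS}(1,2)$ that is
not shortcut, and Hoda and Riley \cite{HR} gave one of
$F_2 \times F_2$.  Both groups have other Cayley graphs that are
shortcut.  Cashen, Hoda and Woodhouse \cite{CHW} found snowflake
groups that have simply connected asymptotic cones and a Cayley graph
that is not shortcut, and left open whether some other graph would do
better.  These results are consistent with the hope that a group with
good coarse geometry always has a good graph, and that the shortcut
properties of groups are quasi-isometry invariants.  We show that both
hopes fail, even for the weaker of the two properties and even for a
finite extension of a $\CAT(0)$ group.

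\subsection{Summary of results}

Our main result is the following.

\begin{mainthm}[Proposition~\ref{prop:H}, Theorem~\ref{thm:cycles}]
  \label{main:A}
  There is a torsion-free group $G$ with a finite classifying space,
  and a normal subgroup $H$ of index four, with the following
  properties.
  \begin{enumerate}
  \item $H$ is the fundamental group of a compact nonpositively curved
    space.  In particular, $H$ is strongly shortcut.
  \item If $G$ acts properly and cocompactly on a connected graph
    $\Gamma$ then there is $\kappa \ge 1$ such that, for every large
    $D$, the graph $\Gamma$ has an isometric cycle of length between
    $D/\kappa$ and $D$.  In particular, $G$ is not shortcut.
  \end{enumerate}
\end{mainthm}

A fortiori, $G$ lies in none of the classes of strongly shortcut
groups listed above.

\begin{mainthm}[Corollary~\ref{cor:qi}, Corollary~\ref{cor:cones}]
  \label{main:B}
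  Neither the shortcut property nor the strong shortcut property
  passes to overgroups of index two.  Hence neither is a
  commensurability invariant or a quasi-isometry invariant of groups.
  The group $G$ has quadratic Dehn function, and every asymptotic cone
  of every Cayley graph of $G$ is bilipschitz equivalent to a
  $\CAT(0)$ space and yet contains an isometrically embedded circle.
\end{mainthm}

The same obstruction rules out several other fine properties.

\begin{mainthm}[Theorem~\ref{thm:neck}, Corollary~\ref{cor:other}]
  \label{main:C}
  The following hold for the group $G$.
  \begin{enumerate}
  \item For each finite generating set, the Rips complex $\VR_D(G)$
    has infinite second homology for all large $D$.
  \item No Cayley graph of $G$ is almost convex.
  \item No geodesic space on which $G$ acts geometrically has a
    geodesic combing.
  \end{enumerate}
\end{mainthm}

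Rips complexes are contractible at all large scales for hyperbolic
groups, by a theorem of Rips, and for $\Z^n$ with its standard
generators, by a theorem of Virk \cite{Virk,Zar}.  Li and S\'anchez
Salda\~na \cite{LS} call this property type~R.  Theorem~\ref{main:C}
shows that a group with a finite classifying space can fail to be of
type~R for every generating set.  Our threshold for $D$ depends on the
generating set, so we do not address the question, recorded in
\cite{DZ}, of finding a single contractible Rips complex.  Almost
convexity is due to Cannon \cite{Can}.  Elder \cite{Eld} considered
whether it follows from a quadratic Dehn function, and studied one
generating set of Stallings' group.  By Theorem~\ref{main:C} it does
not follow, whatever generating set is chosen.

Here is the idea of the proof.  For each $n$, the group $G$ contains a
disk of size $n$ with a flat square at its center.  Each side of the
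square lies on a \emph{mirror}, a set that is moved a bounded distance
by an element reflecting the square in that side.  Up to a bounded
error, the product of two opposite reflections is a power $e^{2n}$ of
a fixed element.  So every invariant metric keeps opposite mirrors
about $n\|e\|$ apart, where $\|e\|$ is the stable length.  Conjugacy
relations force the boundary of the disk to be much shorter than
$n\|e\|$, so the disk is shaped like a flask with a narrow neck.  The
main difficulty is that an arbitrary generating set may create routes
around the flask over which we have no control.  We avoid this by
finding a subset of $G$ whose entire boundary lies along mirrors.  It
yields a map from the Rips complex to the $2$-sphere that has degree
one on the flask.  The subgroup $H$ does not contain the reflections,
and there the conjugacy relations can be realized in nonpositive
curvature.

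The construction uses several known ideas.  The disks are the scaled
copies of a fixed complex that occur in Bestvina-Brady groups
\cite{BB,DL,ABDDY}.  The mirrors come from a variant of Davis's
reflection trick \cite{Dav}.  Gersten \cite{Ger} used conjugacy
relations to constrain translation lengths, and Bowers and Ruane
\cite{BR} studied sheared actions of products with $\Z^n$.  The idea
of making it cheap to travel along a level set is suggested by the
example of Hoda and Riley \cite{HR}.

\subsection{Structure of the paper}

Section~\ref{sec:defs} fixes terminology.  Section~\ref{sec:fill}
introduces necks and shows that they produce isometric cycles.
Section~\ref{sec:groups} constructs $G$ and $H$ and proves that $H$ is
$\CAT(0)$.  Section~\ref{sec:mirrors} studies the mirrors of $G$.
Section~\ref{sec:main} finds necks in every geodesic space on which
$G$ acts geometrically and deduces the main theorems.

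\section{Definitions}
\label{sec:defs}

\subsection{Shortcut graphs and groups}

Graphs are connected and simplicial, with edges of length one.  A
\emph{cycle} in a graph is a closed edge path.  It is \emph{isometric}
if it is an isometric embedding of a circle.  If a cycle of length at
least four is not isometric then two of its vertices are closer in the
graph than they are along the cycle \cite[Proposition~3.3]{Hoda22}.  A
graph is \emph{shortcut} if the lengths of its isometric cycles are
bounded, and \emph{strongly shortcut} if, for some $\xi > 1$, the
lengths of its $\xi$-bilipschitz cycles are bounded
\cite[Proposition~3.5]{Hoda22}.  A group is \emph{(strongly) shortcut}
if it has a proper cocompact action on such a graph.

\begin{thm}[Hoda {\cite[Theorem~6.2]{Hoda24}}]
  \label{thm:hoda}
  A group that acts properly and cocompactly on a proper $\CAT(0)$
  space is strongly shortcut.
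\end{thm}

An action on a metric space $X$ is \emph{geometric} if it is
isometric, metrically proper and cobounded.  Proper cocompact actions
on graphs are geometric.  The \emph{stable length} of an isometry $g$
is $\|g\| = \lim_k d(x,g^kx)/k$.  It is a conjugacy invariant, it is
at most $d(x,gx)$ for every $x$, it satisfies $\|g^k\| = |k|\,\|g\|$,
and it is subadditive on commuting elements.

A Cayley graph is \emph{almost convex} \cite{Can} if for every $m$
there is $k$ such that any two vertices on a sphere about $1$, at
distance at most $m$ from each other, are joined by a path of length
at most $k$ in the corresponding closed ball.  A \emph{geodesic
combing} of $X$ based at $x_0$ is a choice of a geodesic $\sigma_x$
from $x_0$ to each $x \in X$, extended to be constant after it reaches
$x$, such that for some $k$ we have
$d\bigl(\sigma_x(t),\sigma_y(t)\bigr) \le k$ for all $t$ whenever
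$d(x,y) \le 1$.

\subsection{Rips complexes and fillings}

The \emph{Rips complex} $\VR_r(X)$ is the simplicial complex whose
simplices are the finite subsets of $X$ of diameter at most $r$.
Homology has integer coefficients.  A set of diameter at most $r$
spans an acyclic subcomplex of $\VR_r(X)$.

A \emph{loop} is a finite sequence of points of $X$ that ends where it
starts.  It is a \emph{unit loop} if consecutive points are at
distance at most one, and its \emph{length} is then its number of
steps.  Cycles in graphs are unit loops.  We also regard a loop
$\gamma$ as a simplicial $1$-cycle.  A \emph{filling of $\gamma$ at
scale $r$} is a $2$-chain $\beta$ of $\VR_r(X)$ with
$\partial\beta = \gamma$.

Suppose that $\gamma$ has diameter at most $D$ and that $\beta$ is a
filling of $\gamma$ at scale $D$.  Choose a filling $\beta'$ of
$\gamma$ that is supported in a set of diameter at most $D$ containing
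$\gamma$, and put
\[ \langle\beta\rangle_D = [\beta - \beta'] \in H_2\bigl(\VR_D(X)\bigr). \]
This class does not depend on $\beta'$, since by acyclicity any choice
is homologous to any filling supported on the points of $\gamma$.

\section{Filling properties and necks}
\label{sec:fill}

In this section $X$ is a geodesic space that is quasi-isometric to a
$\CAT(0)$ space.  We describe a kind of loop that obstructs the
shortcut property, almost convexity and geodesic combings.

\begin{lem}
  \label{lem:kappa}
  There is $\kappa \ge 1$ such that, for all $r \ge 1$, the inclusion
  $\VR_r(X) \to \VR_{\kappa r}(X)$ induces the zero map on $H_2$.
\end{lem}
\begin{proof}
  Let $\phi \colon X \to E$ be a quasi-isometry to a $\CAT(0)$ space
  and let $\phi'$ be a quasi-inverse.  For some $a$ independent of
  $r$, the map $\phi$ sends a $2$-cycle $z$ of $\VR_r(X)$ into
  $\VR_{ar}(E)$.  The geodesic contraction of $E$ to a point is a
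  homotopy through $1$-Lipschitz maps.  Taking small time steps, we
  join the inclusion of the support of $\phi_*z$ to a constant map by
  a sequence of simplicial maps to $\VR_{2ar}(E)$ in which consecutive
  maps are contiguous.  So $\phi_*z$ bounds in $\VR_{2ar}(E)$.  For
  $\kappa$ large and independent of $r$, the map $\phi'$ sends
  $\VR_{2ar}(E)$ into $\VR_{\kappa r}(X)$, and $\phi'\circ\phi$ is
  contiguous to the inclusion $\VR_r(X) \to \VR_{\kappa r}(X)$.
\end{proof}

Fix such a $\kappa$.

\begin{defn}
  Let $D \ge 3\kappa$.  A \emph{$D$-neck} is a unit loop of length at
  most $D/2$ that has a filling $\beta$ at scale $D/\kappa$ with
  $\langle\beta\rangle_D \ne 0$.
\end{defn}

By Lemma~\ref{lem:kappa}, two fillings of a loop at scale $D/\kappa$
differ by a boundary in $\VR_D(X)$.  So \emph{every} filling $\beta$
of a $D$-neck at scale $D/\kappa$ has $\langle\beta\rangle_D \ne 0$.
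The next proof follows the inductive construction of disk diagrams in
\cite[Section~4]{Hoda22}, while keeping track of this class.

\begin{prop}
  \label{prop:neckcycle}
  Suppose that $X$ is a graph and that some cycle of $X$ is a
  $D$-neck.  Then $X$ has an isometric cycle whose length lies in
  $(D/\kappa, D/2]$.
\end{prop}
\begin{proof}
  Suppose not.  We show by induction on length that every cycle
  $\gamma$ of length at most $D/2$ has a filling $\beta$ at scale
  $D/\kappa$ with $\langle\beta\rangle_D = 0$, which is a
  contradiction.  If $\gamma$ has length at most $D/\kappa$ then we
  take a filling supported on its vertices.  Otherwise $\gamma$ has
  length at least four and is not isometric.  So two of its vertices
  are joined by a geodesic $\mu$ that is shorter than both arcs of
  $\gamma$ between them.  Then $\gamma = \gamma_1 + \gamma_2$, where
  $\gamma_1$ and $\gamma_2$ are the shorter cycles formed by $\mu$ and
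  these arcs.  Let $\beta_1$ and $\beta_2$ be their fillings given by
  induction.  The set $\gamma \cup \mu$ has diameter at most $D$, so
  \[ \langle\beta_1+\beta_2\rangle_D
    = \langle\beta_1\rangle_D + \langle\beta_2\rangle_D = 0. \qedhere \]
\end{proof}

\begin{prop}
  \label{prop:neckball}
  Suppose that $X$ has $D$-necks through $x_0$ for arbitrarily large
  $D$.  Then $X$ has no geodesic combing based at $x_0$.  If moreover
  $X$ is a Cayley graph, $x_0 = 1$ and the necks are cycles, then $X$
  is not almost convex.
\end{prop}
\begin{proof}
  A $D$-neck $\gamma$ through $x_0$ lies in the closed ball $B$ of
  radius $D/4$ about $x_0$.  A filling $\beta$ supported in $B$ has
  $\langle\beta\rangle_D = 0$.  So it is enough to show that each
  property provides such a filling at a scale independent of $D$.

  Suppose there is a geodesic combing with constant $k$.  For each
  integer $t \ge 0$, replace every point $x$ of $\gamma$ by
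  $\sigma_x(t)$.  The resulting loops lie in $B$, the first is
  constant, and they are eventually equal to $\gamma$.  Consecutive
  loops differ by a sum of quadrilaterals of diameter at most $k+2$,
  each of which we fill on its own vertices.

  Suppose $X$ is almost convex, with constant $k$ for $m = 3$.  Given
  a cycle in the ball of radius $t \ge 1$ about $1$, move each vertex
  at distance $t$ from $1$ to a neighbor at distance $t-1$.  The
  images of consecutive vertices are joined by a path of length at
  most $k+1$ in the ball of radius $t-1$.  So the cycle differs from a
  cycle in the smaller ball by a sum of cycles of length at most $k+4$
  in the larger ball.  Induction on $t$ gives the required filling.
\end{proof}

\section{The groups \texorpdfstring{$G$}{G} and \texorpdfstring{$H$}{H}}
\label{sec:groups}

In this section we build a disk $L$, a nonpositively curved complex of
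tori $K$ modeled on $L$, a group $W$ obtained by adjoining reflections
to $\pi_1(K)$, and finally $G$ and $H$.  The index $i$ always ranges
over $\Z/4$.

\subsection{A disk}

Let $L_0$ be a square $Q$ with vertices $u_0,u_1,u_2,u_3$ in cyclic
order.  To obtain $L_{j+1}$ from $L_j$, attach a new triangle along
each boundary edge.  Then, at each boundary vertex of $L_j$, fill the
gap between the two new triangles there with a fan of six triangles.
Put $L = L_3$ and $Z_j = \partial L_j$.  We also write $Z_j$ for the
vertex set of this cycle, which has length $4\cdot 6^j$.

For $j \le 2$, each vertex of $Z_j$ has seven consecutive neighbors in
$Z_{j+1}$.  Each vertex of $Z_{j+1}$ has either one neighbor or two
consecutive neighbors in $Z_j$.  Each edge of $Z_{j+1}$ forms a
triangle with a unique vertex of $Z_j$.  All remaining edges of $L$
lie in the cycles $Z_j$.  We call the vertices of $Z_0$
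\emph{corners}, those of $Z_1$ \emph{ring vertices} and those of
$Z_2 \cup Z_3$ \emph{outer vertices}.

Number the ring vertices $v_j$, with $j \in \Z/24$, so that $u_i$ is
adjacent to $v_{6i},\ldots,v_{6i+6}$.  The triangle attached to the
side $u_{i-1}u_i$ of $Q$ then has third vertex $v_{6i}$.  Let
\[ A_i = \{v_{6i-3},\ldots,v_{6i+3}\}. \]
These four arcs cover $Z_1$.  Let $M_i$ consist of $A_i$ together with
all neighbors of its vertices, and let $\bar M_i = M_i \cup Z_0$.

\begin{lem}
  \label{lem:disk}
  The following hold.
  \begin{enumerate}
  \item \label{it:sets} $M_i$ spans a connected subgraph, meets $Z_0$
    in $\{u_{i-1},u_i\}$, and is disjoint from $Z_3$ and from
    $M_{i+2}$.
  \item \label{it:two} A vertex outside $\bar M_i$ has at most two
    neighbors in $\bar M_i$.
  \item \label{it:perp} No edge joins
    $\bar M_i \setminus \bar M_{i+1}$ to
    $\bar M_{i+1} \setminus \bar M_i$.
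  \item \label{it:girth} Every embedded cycle in the dual graph of $L$
    has length at least seven.
  \end{enumerate}
\end{lem}
\begin{proof}
  By symmetry we take $i = 0$.  The set $M_0$ consists of $u_3$ and
  $u_0$, the vertices $v_{-4},\ldots,v_4$, and the arc of $Z_2$ formed
  by the neighbors of $v_{-3},\ldots,v_3$.  This gives
  (\ref{it:sets}).

  (\ref{it:two}) A vertex of $Z_3$ has at most two neighbors in $Z_2$.
  A vertex of $Z_2 \setminus M_0$ has at most one neighbor in
  $M_0 \cap Z_2$.  It has no neighbor in $A_0$, so it has at most one
  in $M_0 \cap Z_1$.  A vertex of $Z_1 \setminus M_0$ has no neighbor
  in $M_0 \cap Z_2$.  If it is $v_{\pm5}$ then its neighbors in
  $\bar M_0$ are $v_{\pm4}$ and one corner, and otherwise they are at
  most two corners.

  (\ref{it:perp}) The set $\bar M_0 \setminus \bar M_1$ consists of
  $v_{-4},\ldots,v_1$ and of vertices of $Z_2$ whose ring neighbors
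  are all among $v_{-4},\ldots,v_2$.  The set
  $\bar M_1 \setminus \bar M_0$ consists of $v_5,\ldots,v_{10}$ and of
  vertices of $Z_2$ whose ring neighbors are all among
  $v_4,\ldots,v_{10}$.  Since adjacent vertices of $Z_2$ have a common
  ring neighbor, no edge joins the two sets.

  (\ref{it:girth}) The cycle is a simple closed curve in the interior
  of $L$ that encloses at least one vertex.  Take an enclosed vertex
  in $Z_j$ with $j$ maximal.  Then $j \le 2$, and the curve crosses
  all seven edges from this vertex to $Z_{j+1}$.
\end{proof}

\subsection{A complex of tori}

Regard $Q$ as a unit square and the other faces of $L$ as unit
equilateral triangles.  To each face associate the flat torus obtained
by dividing the plane by the lattice generated by the sides of the
face.  Each side determines a closed geodesic of length one through
the origin of the torus, which we call a \emph{circle}.  Opposite
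sides of $Q$ determine the same circle.  Let $K$ be obtained from
these tori by identifying the origins to a single vertex $*$ and
identifying circles that come from the same edge of $L$, respecting
directions.

The group $V = \pi_1(K,*)$ has a generator $(y,y')$ for each directed
edge of $L$.  The relations say that $(y',y) = (y,y')^{-1}$, that the
sides of each face commute and have trivial product when read around
the face, and that $(u_0,u_1) = (u_3,u_2)$.  We put
$e_i = (u_i,u_{i+1})$, so that $e_{i+2} = e_i^{-1}$.

Let $K_i \subset K$ be the union of the circles and tori of those
edges and faces whose vertices all lie in $\bar M_i$.  It contains the
torus of $Q$.  The group $\pi_1(K_i)$ is generated by $e_i$ and the
edges with both ends in $M_i$.  Since $v_{6i\pm6} \notin M_i$, the
circle of $e_i$ lies in no other torus of $K_i$.  Hence there is an
isometric involution $\rho_i$ of $K_i$ that acts on the torus of $Q$
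as the reflection fixing $e_{i-1}$ and reversing $e_i$, and is the
identity elsewhere.  If $j = i \pm 1$ then $\rho_i$ and $\rho_j$
preserve $K_i \cap K_j$ and commute there.

\begin{lem}
  \label{lem:K}
  The complex $K$ is nonpositively curved and each $K_i$ is locally
  convex.  If $j = i \pm 1$ then, near any point of $K_i \cap K_j$,
  the nearest point projection to $K_j$ maps $K_i$ into
  $K_i \cap K_j$.
\end{lem}
\begin{proof}
  Let $\Lk$ be the link of $*$ and let $\Lk_i$ be its link in $K_i$.
  Every point of $K$ has a neighborhood modeled on an open subset of
  the Euclidean cone over $\Lk$, so we may work in this cone.  The
  vertices of $\Lk$ are the directed circles.  Each torus contributes
  a cycle of length $2\pi$, with edges of length $\pi/3$ or $\pi/2$.

  Let $I$ be the bipartite incidence graph of tori and circles.  We
  claim that every embedded cycle of $I$ visits at least six tori.  A
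  cycle avoiding the two circles of $Q$ is a cycle in the dual graph
  of $L$, and Lemma~\ref{lem:disk}(\ref{it:girth}) applies.  Any other
  cycle contains a path of triangles joining two distinct triangles
  adjacent to $Q$.  Together with $Q$ this path forms an embedded
  cycle in the dual graph, and the claim follows again.

  Consider an embedded cycle of $\Lk$ that does not come from a single
  torus, and cut it into maximal arcs each coming from one torus.
  Each arc has length at least $\pi/3$, and it has length $\pi$ if its
  ends are the two directions of one circle.  If two arcs are of the
  latter kind then the cycle has length at least $2\pi$.  Otherwise
  the corresponding closed walk in $I$ backtracks at most once, so its
  image is not a tree.  By the claim there are then at least six arcs,
  and again the length is at least $2\pi$.  Thus $K$ satisfies the
  link condition \cite[Chapter~II.5]{BH}.

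  If $K_i$ were not locally convex then some geodesic of $\Lk$ of
  length less than $\pi$ would meet $\Lk_i$ exactly in its two ends.
  It would consist of one or two edges, coming from triangles not in
  $K_i$.  Such a triangle has at most one side in $K_i$.  So there are
  two edges, coming from distinct triangles that share a side not in
  $K_i$.  This side has an endpoint $z \notin \bar M_i$, and in each
  triangle the side opposite $z$ lies in $K_i$.  Then $z$ has three
  neighbors in $\bar M_i$, contrary to
  Lemma~\ref{lem:disk}(\ref{it:two}).

  Finally, take a point of the cone in a direction $a \in \Lk_i$.  Its
  projection to the cone over $\Lk_j$ is the apex unless
  $d(a,\Lk_j) < \pi/2$, in which case it lies in the direction
  $b \in \Lk_j$ nearest to $a$.  Suppose $b \notin \Lk_i$.  The
  geodesic from $a$ to $b$ ends with a full edge lying in neither
  $\Lk_i$ nor $\Lk_j$.  It is too short to contain two full edges, so
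  this edge starts in $\Lk_i$.  We obtain a triangle that lies in
  neither $K_i$ nor $K_j$ but has a side in each.  One of its vertices
  is in $\bar M_i \setminus \bar M_j$ and another is in
  $\bar M_j \setminus \bar M_i$, contrary to
  Lemma~\ref{lem:disk}(\ref{it:perp}).
\end{proof}

\subsection{Reflections}

Let $W$ be obtained from $V$ by adjoining generators $s_0,\ldots,s_3$
and the relations
\begin{equation}
  \label{eq:W}
  s_i^2 = 1, \qquad [s_i,s_{i+1}] = 1, \qquad s_ie_is_i = e_i^{-1},
  \qquad \bigl[s_i,(y,y')\bigr] = 1,
\end{equation}
the last for all edges with $y,y' \in M_i$.  Put
$\eps_0 = \eps_2 = (1,0)$ and $\eps_1 = \eps_3 = (0,1)$.  Let
$\eps \colon W \to (\Z/2)^2$ kill $V$ and send $s_i$ to $\eps_i$
modulo $2$, and let $W_0 = \ker\eps$.

\begin{prop}
  \label{prop:W}
  There is a compact nonpositively curved polyhedral complex $Y$ such
  that $W$ acts geometrically and cellularly on the universal cover
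  $\tilde Y$, with $W_0$ acting as the group of deck transformations.
  Every generator $(y,y')$ has translation length one.
\end{prop}
\begin{proof}
  Let $J_0 = \{0\}\times[0,1]$, $J_1 = [0,1]\times\{0\}$,
  $J_2 = \{1\}\times[0,1]$ and $J_3 = [0,1]\times\{1\}$.  Let $Y$ be
  the quotient of $K \times [0,1]^2 \times (\Z/2)^2$ by
  \[ (x,a,\eta) \sim \bigl(\rho_i(x),a,\eta+\eps_i\bigr)
    \qquad \text{for $x \in K_i$ and $a \in J_i$.} \]
  The group $(\Z/2)^2$ acts on $Y$ by translating $\eta$.

  We build $Y$ in two steps, using the fact that gluing two compact
  nonpositively curved spaces by an isometry between closed locally
  convex subspaces gives a nonpositively curved space
  \cite[Proposition~II.11.6]{BH}.  First let $Y'$ be two copies of
  $K \times [0,1]$ glued along $K_0\times\{0\}$ by $\rho_0$ and along
  $K_2\times\{1\}$ by $\rho_2$.  It is nonpositively curved.  For
  $j \in \{1,3\}$ let $Y'_j \subset Y'$ be the union of the two copies
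  of $K_j \times [0,1]$.

  We check that $Y'_j$ is locally convex.  This needs an argument only
  near the gluing locus, say near $K_0 \times \{0\}$.  The distance
  between nearby points $b,b' \in Y'_j$ in different copies is the
  minimum of $d(b,a) + d(\rho_0a,b')$ over $a \in K_0\times\{0\}$.
  Let $\pi$ be the local nearest point projection to
  $K_j \times [0,1]$.  By Lemma~\ref{lem:K}, its restriction to
  $K_0\times\{0\}$ is the projection to $(K_0\cap K_j)\times\{0\}$,
  and so commutes with $\rho_0$.  Replacing $a$ by $\pi(a)$ therefore
  increases neither term.  Hence the geodesic from $b$ to $b'$ lies in
  $Y'_j$.

  Since $\rho_j$ commutes with the gluing maps, it induces an
  isometric involution of $Y'_j$.  The space $Y$ consists of two
  copies of $Y'\times[0,1]$ glued along $Y'_1\times\{0\}$ and
  $Y'_3\times\{1\}$ by these involutions.  So $Y$ is nonpositively
  curved.

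  The lifts of the $(\Z/2)^2$-action to $\tilde Y$ form a group that
  acts geometrically, and we now identify it with $W$.  Fix a lift
  $\tilde K\times[0,1]^2$ of the piece $\eta = 0$ and a vertex
  $\tilde *$ of $\tilde K$.  Let $s_i$ be the lift of $\eps_i$ that
  fixes $\{\tilde *\}\times J_i$.  Point stabilizers inject into
  $(\Z/2)^2$, so $s_i$ is an involution commuting with $s_{i+1}$.  It
  acts on $\pi_1(K_i)$ by conjugation as $\rho_i$ does.

  The copies of $\tilde K\times[0,1]$ in $\tilde Y'$ are the vertices
  of a tree, whose edges are the components of the preimage of the
  gluing locus.  The group $W'$ of lifts of the $\Z/2$-action on $Y'$
  is transitive on the vertices, with stabilizer $V$.  It has two
  orbits of edges, with representatives inverted by $s_0$ and $s_2$.
  By Bass-Serre theory,
  \[ W' = \bigl(\pi_1(K_0)\rtimes\langle s_0\rangle\bigr)
    *_{\pi_1(K_0)} V *_{\pi_1(K_2)}
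    \bigl(\pi_1(K_2)\rtimes\langle s_2\rangle\bigr). \]
  The same argument applied to $Y'_j$ shows that the stabilizer $W'_j$
  in $W'$ of its lift through $\{\tilde *\}\times[0,1]$ is generated
  by $\pi_1(K_j)$, $s_0$ and $s_2$.  Applying the argument once more,
  to the second gluing, shows that the full group of lifts is
  \[ \bigl(W'_1\rtimes\langle s_1\rangle\bigr) *_{W'_1} W' *_{W'_3}
    \bigl(W'_3\rtimes\langle s_3\rangle\bigr). \]
  This is the group presented by \eqref{eq:W}, and $\eps$ is its
  action on $Y$.  Lastly, the circles of $K$, placed over the center
  of $[0,1]^2$, are closed geodesics of length one in $Y$.
\end{proof}

\subsection{HNN extensions}

Let $f_1,\ldots,f_{864} \in V$ be the directed edges of $Z_3$ in
cyclic order, and put $p = 30000$.  Define
\[ P = \bigl\{(w,z) \in W\times\Z^2 : z \equiv \eps(w) \bmod 2\bigr\}, \]
and identify $W_0$ with the subgroup $W_0\times\{0\}$ of $P$.  Our
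group is the multiple HNN extension
\[ G = \bigl\langle P,\, t_0,\ldots,t_{864} \bigm|
  t_0e_1t_0^{-1} = e_0,\ \ t_jf_j^{\,p}t_j^{-1} = e_0
  \text{ for $1 \le j \le 864$} \bigr\rangle. \]
Let $H$ be the kernel of the surjection $G \to (\Z/2)^2$ that sends
$(w,z)$ to $\eps(w)$ and kills the $t_j$.

\begin{prop}
  \label{prop:H}
  The group $G$ is torsion-free and has a finite classifying space.
  The group $H$ is the fundamental group of a compact nonpositively
  curved space.
\end{prop}
\begin{proof}
  The product action of $P$ on $\tilde Y\times\R^2$ is geometric and
  cellular.  It is free, because an element with a fixed point has
  $z = 0$ and so lies in $W_0$.  Thus $P$ has a finite classifying
  space, and so does its HNN extension $G$ over infinite cyclic
  subgroups.  In particular $G$ is torsion-free.

  Identify $u_0,u_1,u_2,u_3$ with $(0,0),(1,0),(1,1),(0,1)$ in $\R^2$.
  Assign to each vertex $y$ of $L$ a corner $\bar y$ such that
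  $\bar y \in M_i$ whenever $y \in M_i$, with $\bar y = y$ on $Z_0$
  and $\bar y = u_0$ on $Z_3$.  This is possible by
  Lemma~\ref{lem:disk}(\ref{it:sets}): a vertex lies in at most two of
  the $M_i$, these are consecutive, and $u_i \in M_i \cap M_{i+1}$.
  Send $(y,y')$ to the translation by $\bar y' - \bar y$.  Send $s_0$
  and $s_2$ to the linear reflection negating the first coordinate,
  and $s_1$ and $s_3$ to the one negating the second.  This respects
  the relations of $V$ and \eqref{eq:W}, so it defines an action of
  $W$ on $\R^2$.  The subgroup $W_0$ acts by translations, giving a
  homomorphism $\psi\colon W_0 \to \Z^2$.  Every $W$-conjugate of an
  $f_j$ lies in $\ker\psi$, and every $W$-conjugate of $e_0$ or $e_1$
  maps to a unit vector.

  Put $\lambda = \sqrt{p^2-1}$, and let
  $P_0 = P \cap H = W_0\times(2\Z)^2$ act on $\tilde Y\times\R^2$ by
  \[ (w,z)\cdot(x,a) = \bigl(wx,\ a + z + \lambda\psi(w)\bigr). \]
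  This action is free and geometric, so its quotient $Y_0$ is compact
  and nonpositively curved.  By Proposition~\ref{prop:W}, each
  $P$-conjugate of $f_j^{\,p}$ has translation length $p$, and each
  $P$-conjugate of $e_0$ or $e_1$ has translation length
  $\sqrt{1+\lambda^2} = p$.

  Since $P$ surjects onto $G/H$, the group $H$ acts on the Bass-Serre
  tree of $G$ with one orbit of vertices and finitely many orbits of
  edges.  So $H$ is a multiple HNN extension of $P_0$ in which each
  stable letter conjugates a $P$-conjugate of $e_1$ or of some
  $f_j^{\,p}$ to a $P$-conjugate of $e_0$.  It is therefore the
  fundamental group of the space obtained from $Y_0$ by attaching
  finitely many flat cylinders, each along two closed geodesics of
  length $p$.  This space is nonpositively curved
  \cite[Proposition~II.11.13]{BH}.
\end{proof}

\section{Mirrors}
\label{sec:mirrors}

In this section we define the mirrors of $G$, construct a subset of
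$G$ whose boundary lies along them, and show that parallel mirrors are
far apart in every invariant metric.

\subsection{An ambient group}

Let $\hat W$ be the group generated by the vertices of $L$ and by
$s_0,\ldots,s_3$, with the following relations.
\begin{itemize}
\item[(R1)] $[y,y'] = 1$ whenever $y$ and $y'$ lie in a common face.
\item[(R2)] $u_0u_2 = u_1u_3$.
\item[(R3)] $[s_i,y] = 1$ for $y \in M_i$.
\item[(R4)] $s_i^2 = [s_i,s_{i+1}] = (s_iu_i^{-1}u_{i+1})^2 = 1$.
\end{itemize}
The \emph{height} $h\colon \hat W \to \Z$ sends every vertex to $1$
and every $s_i$ to $0$.

\begin{lem}
  \label{lem:kernel}
  The assignment $(y,y') \mapsto y^{-1}y'$, $s_i \mapsto s_i$ defines
  an isomorphism from $W$ to $\ker h$.
\end{lem}
\begin{proof}
  We build $\hat W$ in stages and follow the kernel of the height.  We
  use the following observation.  If an element of height zero
  commutes with an element of height one then its normal closures in
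  the whole group and in the kernel coincide.  So imposing it as a
  relator on the group has the effect of imposing it on the kernel.

  The relations (R1) define a right-angled Artin group.  Every
  $3$-cycle in its defining graph lies in a face of $L$, so its flag
  complex is $L$ with a tetrahedron in place of $Q$.  This complex is
  simply connected.  By the theorem of Dicks and Leary \cite{DL}, the
  kernel is then generated by the elements $y^{-1}y'$ given by
  directed edges, subject only to the relations that reversing an edge
  inverts it and that the sides of each triangle commute and have
  trivial product.  After eliminating the diagonals of $Q$, this is
  our presentation of $V$ without the relation
  $(u_0,u_1) = (u_3,u_2)$.  That relation is equivalent to (R2), and
  its relator commutes with $u_0$.  So, once (R2) is imposed, the
  kernel is $V$.

  Next adjoin each $s_i$ with the single relation $[s_i,u_i] = 1$.
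  This amalgamates with $\langle u_i\rangle\times\langle s_i\rangle$
  over $\langle u_i\rangle$.  Since $h$ maps $\langle u_i\rangle$
  isomorphically onto $\Z$, the effect on the kernel is to take a free
  product with $\langle s_i\rangle$.

  Now impose (R3) one vertex at a time, moving away from $u_i$ along a
  spanning tree of $M_i$.  If $s_i$ already commutes with $y$, and
  $y'$ is adjacent to $y$, then the relation $[s_i,y'] = 1$ is given
  by the relator $[s_i,y^{-1}y']$, which commutes with $y$.  At the
  end of this stage $s_i$ commutes with every edge having both ends in
  $M_i$.  Finally, all three relators in (R4) now commute with $u_i$.
  The resulting presentation of the kernel is \eqref{eq:W}.
\end{proof}

From now on we regard $W$ as a subgroup of $\hat W$.  The homomorphism
$\eps$ extends to $\hat W$ by killing the vertices.  We put
$S = \langle s_0,s_1,s_2,s_3\rangle$.

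\subsection{The outer set}

Let $y$ be a vertex that is not a corner.  Let $C_y \le \hat W$ be
generated by the neighbors of $y$ and by those $s_i$ with
$y \in M_i$.  The only relations involving $y$ say that it commutes
with these generators.  So $\hat W$ is an HNN extension, with stable
letter $y$ centralizing $C_y$, of the subgroup $\hat W_y$ generated by
the other generators.  Let $B_y$ be the set of $g \in \hat W$ such
that the geodesic from $\hat W_y$ to $g\hat W_y$ in the Bass-Serre
tree passes through $y\hat W_y$ or $y^{-1}\hat W_y$.  It has the
following properties.
\begin{itemize}
\item[(B1)] $B_y$ is disjoint from $\hat W_y$ and is invariant under
  right multiplication by every generator other than $y$.
\item[(B2)] If exactly one of $g$ and $gy$ lies in $B_y$ then the
  other lies in $C_y$.
\item[(B3)] $B_y$ contains every element represented by a word that
  begins with $y^{\pm1}$ and has no subword $y^{\pm1}wy^{\mp1}$ with
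  $w$ representing an element of $C_y$.
\end{itemize}
Indeed, (B1) is immediate and (B3) is Britton's Lemma.  For (B2), the
edge $gC_y$ joining $g\hat W_y$ to $gy\hat W_y$ must be one of the two
edges $C_y$ and $y^{-1}C_y$.

Define the \emph{outer set} $O = O^+ \setminus O^-$, where
\[ O^+ = \bigcup_{\delta \in S}\ \bigcup_{y \text{ outer}} \delta B_y,
  \qquad
  O^- = \bigcup_{\delta \in S}\ \bigcup_{y \text{ ring}} \delta B_y. \]
The next lemma says that, at positive heights, one can only leave $O$
through the ring.

\begin{lem}
  \label{lem:outer}
  Let $x$ be a generator of $\hat W$, and let $g$ and $g' = gx^{\pm1}$
  both have positive height.  If exactly one of them lies in $O$ then
  $x$ is a ring vertex and one of $g$ and $g'$ lies in $SC_x$.
\end{lem}
\begin{proof}
  By (B1), membership in $\delta B_y$ can change only if $x = y$.  So
  $x$ is a ring vertex or an outer vertex and, by (B2), the conclusion
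  holds in the first case.

  Suppose $x$ is outer, and say $g' \in O$ and $g \notin O$.
  Membership in $O^-$ does not change, so $g \notin O^+ \cup O^-$.
  Hence $g' \in \delta B_x$ for some $\delta \in S$, and (B2) gives
  $\delta^{-1}g \in C_x$.  Write $\delta^{-1}g$ as a word in the given
  generators of $C_x$ using as few vertex letters as possible.  There
  is at least one such letter because $h(g) > 0$.  So the word has the
  form $\delta'y^{\pm1}w'$, where $\delta'$ is a word in the $s_i$ and
  $y$ is a neighbor of $x$.  As $x$ is outer, $y$ is not a corner.  A
  subword $y^{\pm1}wy^{\mp1}$ with $w$ representing an element of
  $C_y$ could be replaced by $w$, so by minimality there is none.  By
  (B3) we have $g \in \delta\delta'B_y \subset O^+ \cup O^-$, a
  contradiction.
\end{proof}

A \emph{reflection} is an element $r = \delta s_i\delta^{-1}$ with
$\delta \in S$.  Its \emph{parity} is that of $i$, which is determined
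by $\eps(r)$.  Put $u = u_0$ and fix an integer $n \ge 2$.  The
\emph{mirror} of $r$ is
\[ \Mir_n(r) = \bigl\{(w,z) \in P :
  (u^nw)^{-1}\,r\,(u^nw) \in \{s_i,s_{i+2}\}\bigr\}. \]
Let $\mathcal{A}$ be the finite generating set of $G$ consisting of
the elements $(y,y')$, $(s_i,\eps_i)$, $(1,2\eps_i)$ and $t_j$ and
their inverses.

\begin{prop}
  \label{prop:outer}
  There is a subset $O_n \subset G$ with the following properties.
  \begin{enumerate}
  \item An element $(w,z) \in P$ lies in $O_n$ if and only if
    $u^nw \in O$.
  \item If $a \in \mathcal{A}$ and exactly one of $g$ and $ga$ lies in
    $O_n$ then $g$ lies in $\Mir_n(r)$ for some reflection $r$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Define $O_n \cap P$ by (1).  We first prove (2) for $g = (w,z)$ and
  $a$ in $P$.  By Lemma~\ref{lem:outer}, the generators $(s_i,\eps_i)$
  and $(1,2\eps_i)$ and their inverses do not change membership.  So
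  $a = y^{-1}y'$ for an edge $yy'$.  The three elements
  \[ u^nw, \qquad u^nwy^{-1}, \qquad u^nwy^{-1}y' \]
  have positive height.  By Lemma~\ref{lem:outer}, one of $y$ and $y'$
  is a ring vertex $v$, and one of the three elements lies in
  $\delta C_v$ for some $\delta \in S$.  Choose $i$ with $v \in A_i$.
  Then $s_i$ commutes with $v$ and all its neighbors.  It also
  commutes with every $s_j$ such that $v \in M_j$, because
  $v \notin M_{i+2}$.  So $s_i$ centralizes $C_v$, $y$ and $y'$.
  Hence $(u^nw)^{-1}\delta s_i\delta^{-1}(u^nw) = s_i$, that is,
  $g \in \Mir_n(\delta s_i\delta^{-1})$.

  The edges $e_0$, $e_1$ and $f_j$ have no ring vertex as an endpoint.
  So the previous paragraph also shows that $O_n \cap P$ is invariant
  under right multiplication by the associated subgroups of the HNN
  extension $G$.  An element $g \in G \setminus P$ has a reduced form
  $g_0t_j^{\pm1}g_1\cdots$, in which $g_0 \in P$ is determined up to
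  right multiplication by an associated subgroup.  Declare that
  $g \in O_n$ if and only if $g_0 \in O_n$.  Then right multiplication
  by a stable letter never changes membership, and right
  multiplication by an element of $P$ does not change it outside $P$.
  This proves (2).
\end{proof}

\subsection{Distance between mirrors}

Let $G$ act geometrically on a geodesic space $X$, and fix
$x_0 \in X$.  Since $G$ is torsion-free, we may identify it with the
orbit $Gx_0$.  The relations of $G$ give
\begin{equation}
  \label{eq:tau}
  \tau := \|e_0\| = \|e_1\| = p\,\|f_j\| \qquad \text{for all $j$.}
\end{equation}
By Proposition~\ref{prop:H}, the space $X$ is $H$-equivariantly
quasi-isometric to a $\CAT(0)$ space on which $e_0$ has positive
translation length.  So $\tau > 0$, and the results of
Section~\ref{sec:fill} apply to $X$.  From now on $c$ denotes a
constant that depends only on the action and on $x_0$, and that may
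increase from line to line.

\begin{prop}
  \label{prop:far}
  If $r$ and $r'$ are distinct reflections of the same parity then
  \[ d\bigl(\Mir_n(r),\Mir_n(r')\bigr) \ge n\tau - c. \]
\end{prop}
\begin{proof}
  Let $i \in \{0,1\}$ be their parity and put $q = s_is_{i+2}$.  Both
  $r$ and $r'$ are conjugates of $s_i$ or $s_{i+2}$ within the
  dihedral group $\langle s_i,s_{i+2}\rangle$.  So $rr' = q^k$ for
  some $k \ne 0$.

  The element $s_i$ commutes with $u$.  The element $s_{i+2}$ commutes
  with $ue_i$, which is $u_1$ if $i = 0$ and $u_3$ if $i = 1$.  Both
  elements invert $e_i$, and $e_i$ commutes with $u$.  Therefore $q$
  commutes with $e_i$ and
  \[ u^{-n}qu^n = s_i\,e_i^{\,n}s_{i+2}e_i^{-n} = q\,e_i^{-2n}. \]
  Consider the elements $\tilde r = (u^{-n}ru^n,\eps_i)$ and
  $\tilde r' = (u^{-n}r'u^n,\eps_i)$ of $P$.  We have
  $\tilde r^{-1}\tilde r' = (qe_i^{-2n})^k \in W_0$, so
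  \[ \|\tilde r^{-1}\tilde r'\| \ge \|qe_i^{-2n}\| \ge 2n\tau - \|q\|. \]
  If $g \in \Mir_n(r)$ then $g^{-1}\tilde rg$ is $(s_i,\eps_i)$ or
  $(s_{i+2},\eps_i)$, so $d(g,\tilde rg) \le c$.  Likewise
  $d(g',\tilde r'g') \le c$ for $g' \in \Mir_n(r')$.  Hence
  \[ \|\tilde r^{-1}\tilde r'\| \le d(\tilde rg,\tilde r'g)
    \le 2c + 2d(g,g'), \]
  and the proposition follows.
\end{proof}

\section{The group \texorpdfstring{$G$}{G} is not shortcut}
\label{sec:main}

We now find necks in the space $X$ and deduce the results of the
introduction.

\subsection{An essential sphere}

\begin{thm}
  \thmlabelplaceholder
  \label{thm:neck}
  Let $G$ act geometrically on a geodesic space $X$ and let
  $x_0 \in X$.  For all large $D$, the following hold.
  \begin{enumerate}
  \item The image of $H_2\bigl(\VR_D(Gx_0)\bigr)$ in
    $H_2\bigl(\VR_D(X)\bigr)$ contains an element of infinite order.
  \item There is a $D$-neck through $x_0$.  If $X$ is a graph and
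    $x_0$ is a vertex then it can be taken to be a cycle.
  \end{enumerate}
\end{thm}
\begin{proof}
  By \eqref{eq:tau} we can fix $k \ge 1$ such that
  $\lceil d(1,f_j^k)\rceil \le 2k\tau/p$ for all $j$.  Given a large
  $D$, choose a multiple $n$ of $k$ with
  \[ 7D \le n\tau \le 8D. \]
  By Proposition~\ref{prop:far}, mirrors of distinct reflections of
  the same parity are then more than $6D$ apart.

  \emph{A map to the sphere.}  Choose a map $\pi\colon X \to G$ that
  is the identity on $G$ and moves points a distance at most $c$.
  Define $\alpha_0,\alpha_1,\alpha_2 \colon X \to \{0,1\}$ as follows.
  For $i \in \{0,1\}$, let $\alpha_i(x) = 1$ if and only if
  $d\bigl(x,\Mir_n(s_i)\bigr) \le 3D$.  Let $\alpha_2(x) = 1$ if and
  only if $\pi(x) \in O_n$.  We claim that
  \begin{equation}
    \label{eq:three}
    \text{on any set of diameter at most $D$, one of
      $\alpha_0,\alpha_1,\alpha_2$ is constant.}
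  \end{equation}
  Let $T$ be such a set, and suppose that $\alpha_2$ is not constant
  on $T$.  On a geodesic between two points of $T$ there are points
  $x$ and $x'$ with $d(x,x') \le 1$ and
  $\alpha_2(x) \ne \alpha_2(x')$.  By properness,
  $\pi(x)^{-1}\pi(x')$ is a word of bounded length in $\mathcal{A}$.
  So, by Proposition~\ref{prop:outer}, the point $x$ is within $c$ of
  a point $g$ of some mirror $\Mir_n(r)$.  All of $T$ is within
  $2D + c \le 3D$ of $g$.  Let $i \in \{0,1\}$ be the parity of $r$.
  If $r = s_i$ then $\alpha_i = 1$ on $T$.  Otherwise $g$ is more than
  $6D$ from $\Mir_n(s_i)$, and $\alpha_i = 0$ on $T$.  This proves
  \eqref{eq:three}.

  Extend $(\alpha_0,\alpha_1,\alpha_2)$ affinely over simplices.  By
  \eqref{eq:three} we obtain a map
  \[ F \colon \VR_D(X) \to \partial[0,1]^3 \cong S^2. \]

  \emph{A disk.}  Subdivide each triangle of $L$ into $n^2$ triangles
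  in the usual way.  Subdivide $Q$ into $n^2$ squares and cut each
  along a diagonal.  Call the resulting triangulated disk $L^{(n)}$.
  We label each of its vertices $x$ by an element $\omega(x)$ of
  $\hat W$ of height $n$.  The vertex with barycentric coordinates
  $(m/n,m'/n,m''/n)$ in a triangle $yy'y''$ is labeled
  $y^m(y')^{m'}(y'')^{m''}$.  The vertex $(m/n,m'/n)$ of $Q$ is
  labeled $u^ne_0^me_1^{m'}$.  These rules agree on common edges, by
  (R1) and (R2).  Put
  \[ \phi(x) = u^{-n}\omega(x) \in W_0 \subset G. \]
  Adjacent vertices have images differing by an edge generator or by a
  product of two, so $\phi$ is a simplicial map
  $L^{(n)} \to \VR_c(G)$.

  Let $y$ be a vertex of $L$ that is not a corner.  If $y$ occurs in
  the label of $x$ with positive exponent then $\omega(x) \in B_y$, by
  (B3).  If it does not then $\omega(x) \notin SB_y$, by (B1).  So
  $\omega(x) \in O$ if and only if the label involves an outer vertex
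  and no ring vertex.  In other words,
  \begin{equation}
    \label{eq:annulus}
    \alpha_2\bigl(\phi(x)\bigr) = 1 \iff
    \text{$x$ lies in the closed annulus between $Z_2$ and $Z_3$.}
  \end{equation}

  \emph{A short loop.}  The image $\nu = \phi(\partial L^{(n)})$ is a
  loop whose steps spell $f_1^nf_2^n\cdots f_{864}^n$.  Cut $\nu$ into
  blocks $f_j^k$, and replace each block by a geodesic with the same
  endpoints, divided into as few steps of length at most one as
  possible.  We obtain a unit loop $\gamma$, which is a cycle when $X$
  is a graph and $x_0$ is a vertex.  Its length is at most
  \[ 864\cdot\frac{n}{k}\cdot\frac{2k\tau}{p}
    \le \frac{13824}{30000}\,D < \frac{D}{2}. \]
  Each block and its geodesic together have diameter at most $c$.  So
  $\nu - \gamma = \partial\beta_0$ for a $2$-chain $\beta_0$ at scale
  $c$ supported on $\nu\cup\gamma$, and $\nu\cup\gamma$ has diameter
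  at most $D/4 + c \le D$.

  \emph{The degree.}  Let $\Sigma$ be the $2$-sphere obtained from
  $L^{(n)}$ by coning off its boundary.  Sending the cone point to a
  point of $\nu$ extends $\phi$ to a simplicial map
  $\phi\colon\Sigma \to \VR_D(G)$.  The subdivided cycle $Z_2$ cuts
  $\Sigma$ into an inner disk $L_2$ and an outer disk.  Let $\Delta$
  be the face $\{\alpha_2 = 1\}$ of the cube, and let $\Delta'$ be the
  union of the other five faces.

  By \eqref{eq:annulus}, the map $F\circ\phi$ sends the outer disk
  into $\Delta$.  Every small triangle of the inner disk has a vertex
  off $Z_2$, at which $\alpha_2\circ\phi$ vanishes.  On the image of
  such a triangle either $\alpha_2$ is identically zero or, by
  \eqref{eq:three}, one of $\alpha_0$ and $\alpha_1$ is constant.  So
  $F\circ\phi$ sends the inner disk into $\Delta'$.

  Divide $Z_2$ into consecutive arcs $\zeta_0,\ldots,\zeta_3$ such
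  that each edge of $\zeta_i$ forms a triangle with a vertex of $A_i$.
  The vertices of $L$ on $\zeta_i$ lie in $M_i$, so all labels on
  $\zeta_i$ commute with $s_i$.  Thus $\phi$ sends the vertices of the
  subdivided arc $\zeta_i$ into $\Mir_n(s_i)$.  Since
  $s_i \ne s_{i+2}$, we have
  \[ \alpha_0 = 1 \text{ on } \phi(\zeta_0), \quad
    \alpha_1 = 1 \text{ on } \phi(\zeta_1), \quad
    \alpha_0 = 0 \text{ on } \phi(\zeta_2), \quad
    \alpha_1 = 0 \text{ on } \phi(\zeta_3). \]
  So the four arcs map into the four sides of the square $\Delta$, in
  cyclic order, and $Z_2$ maps to
  $\partial\Delta = \Delta\cap\Delta'$ with degree $\pm1$.  By the
  Mayer-Vietoris sequence, $F\circ\phi\colon\Sigma\to S^2$ has degree
  $\pm1$.  Hence $\phi_*[\Sigma]$ has infinite order in
  $H_2\bigl(\VR_D(X)\bigr)$, which proves (1).

  Finally, $\beta = \phi_*[L^{(n)}] - \beta_0$ is a filling of
  $\gamma$ at scale $c \le D/\kappa$.  Let $\beta'$ be a filling of
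  $\gamma$ supported on its points.  Then $\beta_0+\beta'$ and the
  cone on $\nu$ are two fillings of $\nu$ supported on
  $\nu\cup\gamma$, so they are homologous in $\VR_D(X)$.  Therefore
  $\langle\beta\rangle_D = \phi_*[\Sigma] \ne 0$, and $\gamma$ is a
  $D$-neck.  It meets $Gx_0$, so one of its translates passes through
  $x_0$.  This proves (2).
\end{proof}

\subsection{Consequences}

\begin{thm}
  \label{thm:cycles}
  Let $G$ act properly and cocompactly on a graph $\Gamma$.  There is
  $\kappa \ge 1$ such that, for all large $D$, the graph $\Gamma$ has
  an isometric cycle whose length lies in $(D/\kappa,D/2]$.  In
  particular, $G$ is not shortcut.
\end{thm}
\begin{proof}
  Combine Theorem~\ref{thm:neck} with
  Proposition~\ref{prop:neckcycle}.
\end{proof}

Together with Proposition~\ref{prop:H} and Theorem~\ref{thm:hoda},
this proves Theorem~\ref{main:A}.

\begin{cor}
  \label{cor:qi}
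  Neither the shortcut property nor the strong shortcut property
  passes to overgroups of index two.  In particular, neither is a
  commensurability invariant or a quasi-isometry invariant of groups.
\end{cor}
\begin{proof}
  Choose $H < H' < G$ with both indices equal to two.  The group $H$
  has both properties and $G$ has neither.  So each property is lost
  at one of the two steps.
\end{proof}

\begin{cor}
  \label{cor:cones}
  The group $G$ has quadratic Dehn function.  Every asymptotic cone of
  every Cayley graph of $G$ is bilipschitz equivalent to a $\CAT(0)$
  space and contains an isometrically embedded circle.
\end{cor}
\begin{proof}
  The group $G$ is quasi-isometric to the $\CAT(0)$ group $H$, and it
  contains $\Z^2$ so is not hyperbolic.  Hence its Dehn function is
  quadratic.  Asymptotic cones of $\CAT(0)$ spaces are $\CAT(0)$, and
  quasi-isometries induce bilipschitz equivalences of cones.  Given a
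  scaling sequence $D_m \to \infty$, Theorem~\ref{thm:cycles} provides
  isometric cycles with lengths in $(D_m/\kappa,D_m/2]$, which we may
  translate to pass through the basepoints.  Their ultralimit is an
  isometrically embedded circle of length in $[1/\kappa,1/2]$.
\end{proof}

\begin{cor}
  \label{cor:other}
  For each finite generating set of $G$, the group
  $H_2\bigl(\VR_D(G)\bigr)$ is infinite for all large $D$ and the
  Cayley graph is not almost convex.  No geodesic space on which $G$
  acts geometrically has a geodesic combing.
\end{cor}
\begin{proof}
  The first assertion is Theorem~\ref{thm:neck}(1) for the Cayley
  graph.  The others follow from Theorem~\ref{thm:neck}(2) and
  Proposition~\ref{prop:neckball}.
\end{proof}

\end{document}
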